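\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\GSC}{\mathrm{GSC}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\nil}{\mathrm{nil}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\aug}{aug}
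\DeclareMathOperator{\dv}{div}

\title{The Optimal $m$-step Solvable Mono-anabelian\\ Reconstruction of Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For every $m\geq 1$ we give a functorial group-theoretic algorithm which recovers a number field $K$ and its maximal $m$-step solvable extension $K_m$ from the profinite group $\Gal(K_{m+1}/K)$. The algorithm of Mao and Sa\"idi requires $m+9$ steps and $m\geq 3$. Ours uses no theorem of Neukirch--Uchida type, and we show that $m+1$ cannot be lowered for any $m$ or any $K$. For $m\geq 2$ we also determine the largest extension of $K_m$ inside $K_{m+1}$ which can be recovered from this group.
\end{abstract}
\tableofcontents

\section*{Conventions}
\textbf{Groups}
\begin{itemize}
\item Subgroups of profinite groups are closed. Homomorphisms and cochains on profinite groups are continuous.
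\item For a profinite group $G$, the $i$-th derived subgroup is $G^{[i]}$, with $G^{[0]}=G$. We put $G^i:=G/G^{[i]}$ and $G^{[j,i]}:=G^{[i]}/G^{[j]}$ for $j\geq i$.
\item For a pronilpotent group $P$ and a prime number $\ell$, we write $P=P^{(\ell)}\times P^{(\ell')}$ for the decomposition into the pro-$\ell$ part and the prime-to-$\ell$ part.
\item The augmentation of a completed group ring is denoted by $\aug$.
\end{itemize}
\textbf{Rings and Fields}
\begin{itemize}
\item For a field $K$ of characteristic $0$, $G_K$ is the absolute Galois group and $K_m$ is the maximal $m$-step solvable extension, so that $G_K^m=\Gal(K_m/K)$. We abbreviate $H^i(G_K,-)$ to $H^i(K,-)$, and $K^\times/(K^\times)^n$ to $K^\times/n$.
\item If such a field $\Omega$ contains all roots of unity, its cyclotome is $\Lambda(\Omega):=\varprojlim_n\mu_n(\Omega)$. The cyclotomic character is $\chi=(\chi_\ell)_\ell$, and $\chi^{(p')}:=(\chi_\ell)_{\ell\neq p}$.
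\item A prime $v\mid p$ of a number field $K$ has \emph{degree one} if $K_v=\Q_p$. These primes have density $1$, so the Chebotarev density theorem always supplies primes of degree one.
\item Reciprocity maps send uniformisers to arithmetic Frobenius elements.
\end{itemize}

\section{Introduction}
Birational anabelian geometry asks how much of a field can be read off from its Galois groups. For number fields, the Neukirch--Uchida theorem says that every isomorphism $G_K\iso G_L$ comes from a unique isomorphism of algebraic closures (see Chapter XII of \cite{NSW}). The abelian quotient $G_K^1$, on the other hand, does not determine $K$ (see \cite{AS}). Between these extremes one has the following result.

\begin{Thm}[Sa\"idi--Tamagawa \cite{ST}; Mao \cite{Mao}, Corollary 3.3]
Let $m\geq1$ and let $K,L$ be number fields. For every isomorphism $G_K^{m+2}\iso G_L^{m+2}$, the induced isomorphism $G_K^m\iso G_L^m$ comes from a field isomorphism $K_m\iso L_m$, which is unique if $m\geq 2$.
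\end{Thm}

Sa\"idi and Tamagawa proved this with $m+3$, and Mao lowered the depth to $m+2$. Other quotients of $G_K$ are treated in \cite{KS}. (Solvable variants have also been studied by Tachihara and Tsujimura, in work which we know only through its citation in arXiv:2612.06709.)

Such statements compare two fields and are called \textbf{bi-anabelian}. A \textbf{mono-anabelian} statement builds the field out of one abstract group. The first of these for number fields is due to Hoshi.

\begin{Thm}[Hoshi \cite{Ho1,Ho2}]\label{thm:hoshi}
A solvably closed Galois extension of a number field, with its Galois action, can be reconstructed functorially from its Galois group.
\end{Thm}

Mao and Sa\"idi obtained a version with finitely many steps.

\begin{Thm}[Mao--Sa\"idi \cite{MS}]
For $m\geq 3$, the extension $K_m/K$ with its Galois action can be reconstructed functorially from $G_K^{m+9}$. If $K$ is $\Q$ or imaginary quadratic, then $K$ can be reconstructed from $G_K^6$.
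\end{Thm}

For general $K$, both algorithms use a bi-anabelian theorem as an input. More recently, Zheng \cite{Zh} reconstructed $K$ from $G_K^1$, and $K_1$ from $G_K^2$, when the $L$-series of the representations of the group are supplied as extra data.

In this paper we find the exact number of steps which is needed when nothing but the group is given. We first fix the meaning of the word ``reconstruction''.

\begin{defn}\label{def:rec}
A \textbf{model} of depth $n$ of a profinite group $G$ is an isomorphism $\alpha:G\iso\Gal(K_n/K)$, where $K$ is a number field. As in \cite{MS}, $G$ is of \textbf{$\GSC^n$-type} if it has such a model. An isomorphism from $\alpha$ to a model $\alpha':G\iso\Gal(K'_n/K')$ is a field isomorphism $\tau:K_n\iso K'_n$ with $\alpha'(g)=\tau\alpha(g)\tau^{-1}$ for all $g\in G$.

Suppose that a subextension $E$ of every $K_n/K$ is given, compatibly with isomorphisms; for example $E=K_m$. A \textbf{reconstruction} of $E$ is a construction of a field $\mathcal F(G)$ with an action of $G$, which uses only the topological group $G$ and no model of it, together with an $\alpha$-equivariant isomorphism $\iota_\alpha:\mathcal F(G)\iso E$ for every model $\alpha$, such that:
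\begin{itemize}
\item[(R1)] every isomorphism $\phi:G_0\iso G$ induces an isomorphism $\mathcal F(\phi):\mathcal F(G_0)\iso\mathcal F(G)$ with $\iota_\alpha\circ\mathcal F(\phi)=\iota_{\alpha\phi}$ for all $\alpha$;
\item[(R2)] $\iota_{\alpha'}=\tau\circ\iota_\alpha$ for every isomorphism $\tau$ from $\alpha$ to $\alpha'$.
\end{itemize}
\end{defn}

These conditions imply that $\mathcal F$ is a functor, and that conjugation by $g\in G$ induces the given action of $g$ on $\mathcal F(G)$. In all our constructions (R1) holds by transport of structure.

\begin{THM}\label{main1}
Let $m\geq 1$.

(i) There is a reconstruction $G\mapsto F_m(G)$ of $K_m$ from profinite groups of $\GSC^{m+1}$-type. In particular, $G^m\iso\Gal(F_m(G)/F_m(G)^G)$, and for every model $\alpha$ the isomorphism $\iota_\alpha:F_m(G)\iso K_m$ restricts to $F_m(G)^G\iso K$.

(ii) For every number field $K$, the group $G_K^m$ has an automorphism which is not induced by any automorphism of $K_m$. Hence there is no reconstruction of $K_m$ from groups of $\GSC^m$-type.
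\end{THM}

Thus every number field, and even its maximal abelian extension, can be reconstructed from its metabelian Galois group. No bi-anabelian theorem enters the proof. Consequently Theorem \ref{main1} also gives a canonical isomorphism $K_m\iso L_m$ for every isomorphism $G_K^{m+1}\iso G_L^{m+1}$, which answers the two questions in the introduction of \cite{ST}.

Theorem \ref{main1} leaves open how much of the last layer $K_{m+1}/K_m$ is visible in $G_K^{m+1}$. For $m\geq2$ we answer this exactly. Let $K_m^{\nil}$ be the maximal pronilpotent subextension of $K_{m+1}/K_{m-1}$. By adjoining certain square roots to it (Definition \ref{def:sharp}) we obtain a field $K_m^\sharp$ with
$$
K_m\subsetneq K_m^{\nil}\subset K_m^\sharp\subsetneq K_{m+1}.
$$

\begin{THM}\label{main2}
Let $m\geq 2$.

(i) There is a reconstruction of $K_m^\sharp$ from profinite groups of $\GSC^{m+1}$-type.

(ii) Let $K$ be a number field and let $E/K$ be a Galois extension with $K_m\subset E\subset K_{m+1}$. Suppose that some field with an action of $G\cong G_K^{m+1}$ is $\alpha$-equivariantly isomorphic to $E$ for every $\alpha:G\iso G_K^{m+1}$. Then $E\subset K_m^\sharp$.
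\end{THM}

The proofs go as follows. In Section 2 we find the decomposition groups in $G_K^1$ and the cyclotomic character from $G_K^2$, by looking at fixed points in the module $G_K^{[2,1]}$. The local theory of \cite{ST} needs $G_K^3$ for this, and obtains from $G_K^2$ only the characters $\chi_\ell$ up to finite twists. As in Neukirch's work, the arithmetic input is the Brauer group.

In Section 3 we form the ideles as in \cite{Ho1,MS}, and recover $K$ from the elements of the kernel of the reciprocity map which are algebraic over $\Q$. This criterion, and its proof by Kummer theory and the Chebotarev theorem, appear in Section 6 of \cite{Zh}. Its arithmetic content is close to Theorem 3.11 of \cite{Sto} and to the analogue for tori in \cite{LX}. We include a short proof of the form we need.

Applied to open subgroups, Section 3 yields $K_{m-1}$ from $G_K^{m+1}$. In Section 4 we gain one more step for $m\geq 2$ by building radicals out of cocycles. In Section 5 we show that the group determines the Kummer map of $K_m$ up to a unit of a completed group ring. Section 6 removes the effect of this unit when $m=1$. Section 7 measures its effect on the last layer, and proves Theorem \ref{main1} (ii) and Theorem \ref{main2}. That finite-step solvable Galois groups can have automorphisms not coming from the field is also noted in \cite{Mao}.

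\section{Reconstruction of Local Invariants}
In this section $G$ is of $\GSC^2$-type. We put $\Gamma:=G^1$ and $A:=G^{[1]}$, and write the $\Gamma$-module $A$ additively. In proofs, here and later, we fix a model and suppress it from the notation. Thus $\Gamma=\Gal(K_1/K)$ and $A=G_{K_1}^1$. For a prime $v$ of $K$, let $D_v\subset\Gamma$ be the decomposition group.

By the Grunwald--Wang theorem (Chapter X, Theorem 5 in \cite{AT}), finitely many local characters of finite order at distinct primes, archimedean ones included, extend to a global character of finite order. Dually,
\begin{equation}\label{eq:GW}
G_{K_v}^1\iso D_v,\qquad D_v\cap D_{v'}=1\quad\text{for } v\neq v'.
\end{equation}
For a finite prime $v\mid p$, it follows that $D_v^{(\ell)}$ is a finitely generated $\Z_\ell$-module. Its rank is $1$ if $\ell\neq p$, and $1+[K_v:\Q_p]$ if $\ell=p$.

\begin{lem}\label{lem:brauer}
Let $v$ be a finite prime of $K$, and let $Z\subset\Gamma$ be a subgroup with $Z\cap D_{v'}=1$ for all primes $v'\neq v$. Put $E:=K_1^Z$ and $n:=\ell^k$.

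(i) A class in $H^2(E,\mu_n)$ which vanishes locally at all primes above $v$ is zero.

(ii) If $\ell^\infty$ divides $[D_v:D_v\cap Z]$, then $H^2(E,\mu_n)=0$. Otherwise $H^2(E,\mu_n)$ is isomorphic to the $\Gamma$-module of locally constant functions $\Gamma/ZD_v\to\Z/n$.
\end{lem}
\begin{proof}
For each finite subextension $L$ of $E/K$ there is an exact sequence (Theorem 8.1.17 in \cite{NSW})
$$
0\to\Br(L)[n]\to\bigoplus_w\Br(L_w)[n]\to\tfrac1n\Z/\Z .
$$
We pass to the direct limit over $L$. The transition maps multiply local invariants by local degrees, and the last term by the global degree. For $v'\neq v$, the group $D_{v'}$ embeds in $\Gal(E/K)$. Hence $E$ is totally complex, and its local degrees at finite primes $v'\neq v$ are divisible by $\ell^\infty$, as is $[E:K]$. Therefore
$$
H^2(E,\mu_n)=\varinjlim_L\bigoplus_{w\mid v}\Br(L_w)[n].
$$
The degree $[L_w:K_v]$ does not depend on $w$. If its $\ell$-part is unbounded, the limit is zero. Otherwise choose $L_0$ for which this $\ell$-part is maximal. For $L\supset L_0$, divide the invariant at $w$ by the $\ell$-adic unit $[L_w:(L_0)_w]$. These normalised invariants are compatible with the transition maps and with the action of $\Gamma$. They identify the limit with the locally constant functions on the set $\Gamma/ZD_v$ of primes of $E$ above $v$. Both assertions follow.
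\end{proof}

\begin{defn}
An \textbf{$\ell$-line} is a subgroup $Z\subset\Gamma$ isomorphic to $\Z_\ell$. For $k\geq1$ we put
$$
V_k(Z):=(A/\ell^kA)^Z .
$$
This is a $\Gamma$-module. Let $S(Z)\subset\Gamma$ be the subgroup of elements which act on the $\F_\ell$-vector space $V_1(Z)$ as scalars. We define $\Dec(G)$ to be the set of subgroups of $\Gamma$ of the form
$$
\bigcap_{Z'\subset Z\text{ open}}S(Z'),
$$
where $\ell$ is any prime number and $Z$ is any $\ell$-line with $V_1(Z)\neq0$.
\end{defn}

\begin{lem}\label{lem:fixed}
Let $n=\ell^k$, and let $Z$ be an $\ell$-line which acts trivially on $\mu_n$. Then $V_k(Z)\neq0$ if and only if $Z\cap D_v\neq1$ for some finite prime $v\nmid\ell$. In this case $v$ is unique, and there is an isomorphism of $\Gamma$-modules
$$
V_k(Z)\cong(\Z/n)[[\Gamma/ZD_v]]\otimes\mu_n .
$$
\end{lem}
\begin{proof}
Put $E:=K_1^Z$. Lemma \ref{lem:brauer} for the trivial subgroup gives $H^2(K_1,\Z/n)=0$. Since $Z\cong\Z_\ell$, the Hochschild--Serre spectral sequence gives
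$$
H^2(E,\Z/n)\cong H^1(Z,\Hom(A,\Z/n))\cong\Hom(A,\Z/n)_Z .
$$
The second map is evaluation at a generator of $Z$. Both maps are $\Gamma$-equivariant, because $\Gamma$ is abelian. So $V_k(Z)$ is the Pontryagin dual of $H^2(E,\Z/n)=H^2(E,\mu_n)\otimes\mu_n^{\otimes-1}$.

The group $Z$ is torsion-free, and any two of its non-trivial subgroups meet non-trivially. By \eqref{eq:GW}, $Z$ meets at most one $D_v$ non-trivially, and such a $v$ is finite. Hence Lemma \ref{lem:brauer} applies to $Z$. By the formula for the rank of $D_v^{(\ell)}$, the $\ell$-part of $[D_v:D_v\cap Z]$ is finite exactly when $v\nmid\ell$ and $D_v\cap Z\neq1$. Dualising Lemma \ref{lem:brauer} (ii) finishes the proof.
\end{proof}

\begin{Thm}\label{thm:local}
Let $G$ be of $\GSC^2$-type. For every model the following hold.

(i) The map $v\mapsto D_v$ is a bijection from the set of finite primes of $K$ onto $\Dec(G)$.

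(ii) Let $D=D_v$. The residue characteristic $p_D$ of $v$ is the only $p$ for which $D^{(p)}$ has rank at least $2$. This rank is $1+d_D$, where $d_D=[K_v:\Q_{p_D}]$.

(iii) The character $\chi_\ell$ is the only homomorphism $\Gamma\to\Z_\ell^\times$ with the following property. If $D\in\Dec(G)$, $p_D\neq\ell$, $k\geq1$, and $Z$ has index $\ell^k$ in an $\ell$-line contained in $D$, then $D$ acts on $V_k(Z)$ through $\chi_\ell$.

(iv) Let $D=D_v$ and $p=p_D$. The reciprocity map identifies $K_v^\times$ and $\mathcal O_v^\times$ with
$$
k^\times(D):=\{x\in D:\chi^{(p')}(x)\in p^{\Z}\},\qquad
\mathcal O^\times(D):=\{x\in D:\chi^{(p')}(x)=1\}.
$$
If $d_D=1$, its inverse $\nu_D:k^\times(D)\iso\Q_p^\times$ sends an element $x$ with $\chi^{(p')}(x)=p^a$ to $p^a\chi_p(x)^{-1}$.
\end{Thm}
\begin{proof}
Every $\ell$-line acts trivially on $\mu_\ell$. Suppose that $V_1(Z)\neq0$, and let $v$ be the prime of Lemma \ref{lem:fixed}. The same $v$ serves for every open $Z'\subset Z$. Only the identity of a profinite group acts as a scalar on its completed group algebra, so $S(Z')=Z'D_v$. The intersection of these groups is $D_v$. Every finite $v$ occurs, since $D_v$ contains an $\ell$-line with $v\nmid\ell$. With \eqref{eq:GW} this proves (i). Assertion (ii) is the rank formula.

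In (iii), the group $Z$ acts trivially on $\mu_{\ell^k}$. By Lemma \ref{lem:fixed}, $V_k(Z)$ is a faithful $\Z/\ell^k$-module on which $D$ acts through $\chi_\ell$. This determines $\chi_\ell$ on the groups $D_v$ with $v\nmid\ell$, and these generate a dense subgroup of $\Gamma$.

For (iv), let $f$ be the residue degree of $v$. If $x\in D$ induces the $a$-th power of Frobenius, with $a\in\Zh$, then $\chi^{(p')}(x)=p^{fa}$. The map $a\mapsto p^a$ from $\Zh$ to $\prod_{\ell\neq p}\Z_\ell^\times$ is injective, because $\overline\F_p$ is generated by roots of unity. As $\Zh$ and $\Zh/\Z$ are torsion-free, the two sets in (iv) are given by $a\in\Z$ and by $a=0$. The formula for $\nu_D$ is the explicit reciprocity law for $\Q_p(\mu_\infty)/\Q_p$.
\end{proof}

Thus $p_D$, $d_D$, $\chi$, $k^\times(D)$, $\mathcal O^\times(D)$ and $\nu_D$ are defined in terms of $G$ alone. We write $\Dec^{d=1}(G)$ for the set of $D$ with $d_D=1$, and for such $D$ we put $\Frob(D):=\nu_D^{-1}(p_D)$. By the Chebotarev theorem these elements are dense in $\Gamma$, even after omitting finitely many $D$.

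\section{Reconstruction of the Base Field}
\begin{defn}\label{def:F}
Let $G$ be of $\GSC^2$-type. Let $\mathbb I^{\mathrm{fin}}(G)$ be the restricted product of the groups $k^\times(D)$, for $D\in\Dec(G)$, with respect to the subgroups $\mathcal O^\times(D)$. Let $\mathcal P(G)$ be the kernel of
$$
\mathbb I^{\mathrm{fin}}(G)\to G^1,\qquad (x_D)_D\mapsto\prod_Dx_D .
$$
The maps $\nu_D$ define a multiplicative map $\nu$ from $\mathbb I^{\mathrm{fin}}(G)$ to the $\Q$-algebra
$$
R(G):=\prod_{D\in\Dec^{d=1}(G)}\Q_{p_D}.
$$
We define $F(G)\subset R(G)$ to be the subring generated by those elements of $\nu(\mathcal P(G))$ which are algebraic over $\Q$.
\end{defn}

In a model, $\mathbb I^{\mathrm{fin}}(G)\to G^1$ is the reciprocity map on finite ideles. By class field theory its kernel is the closure of the group $K_+^\times$ of totally positive elements. Since $\prod_v\mathcal O_v^\times$ is open,
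\begin{equation}\label{eq:ker}
\mathcal P(G)=K_+^\times\cdot\overline{\mathcal O_K^\times\cap K_+^\times}.
\end{equation}
The next lemma is a well-known case of Sah's lemma.

\begin{lem}\label{lem:sah}
Let $L$ be a number field with exactly $t$ roots of unity. For every $n$, the kernel of $L^\times/n\to L(\mu_n)^\times/n$ is killed by $t$.
\end{lem}
\begin{proof}
The kernel is $H^1(\Delta,\mu_n)$, where $\Delta=\Gal(L(\mu_n)/L)\subset(\Z/n)^\times$. Since $\Delta$ is abelian, a cocycle $c$ satisfies $(\delta-1)c(\delta')=(\delta'-1)c(\delta)$. So the kernel is killed by the ideal of $\Z/n$ generated by the elements $\delta-1$. The subgroup of $\mu_n$ annihilated by this ideal is $\mu_n(L)$. Hence the ideal is generated by $\gcd(n,t)$.
\end{proof}

\begin{prop}[cf. Proposition 6.4 in \cite{Zh}]\label{prop:F}
For every model, $F(G)$ is the image of the diagonal embedding $K\hookrightarrow R(G)$. Hence $G\mapsto F(G)$ is a reconstruction of $K$ from groups of $\GSC^2$-type.
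\end{prop}
\begin{proof}
The set $K_+^\times$ generates the ring $K$. So it suffices to show that $x\in\mathcal P(G)$ lies in $K^\times$ whenever there is a non-zero $f\in\Q[T]$ with $f(x_v)=0$ for all $v$ of degree one.

By \eqref{eq:ker}, $x$ is the product of some $a\in K^\times$ and the image of an element $\xi$ of the profinite completion of $\mathcal O_K^\times$. Let $b_1,\dots,b_r$ be the non-zero roots of $f(aT)$, and put $M:=K(b_1,\dots,b_r)$. Let $U$ be the group of $S$-units of $M$, where $S$ is finite and so large that all $b_i$ lie in $U$. As $U$ is finitely generated, we have $\widehat{\mathcal O_K^\times}\subset\widehat U$ and $U\cap\widehat{\mathcal O_K^\times}=\mathcal O_K^\times$, and all torsion elements of $\widehat U$ lie in $U$. Hence we are done if some $\xi/b_i$ is torsion.

Suppose that none is. Let $t$ be the number of roots of unity in $M$. Choose $n$ such that none of the elements $(\xi/b_i)^{jt}$ with $1\leq i,j\leq r$ is an $n$-th power in $\widehat U$. Choose $y_i\in U$ congruent to $\xi/b_i$ modulo $n$-th powers. An element of $U$ which is an $n$-th power in $M$ is one in $U$. So by Lemma \ref{lem:sah} each $y_i$ has order greater than $r$ in $M(\mu_n)^\times/n$. The kernels of the $r$ corresponding Kummer characters have index greater than $r$, and therefore do not cover $G_{M(\mu_n)}$. By the Chebotarev theorem there is a prime $w$ of $M(\mu_n)$, of degree one and not above $S$, at which no $y_i$ is an $n$-th power.

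The prime $v$ of $K$ below $w$ has degree one. The map $\widehat U\to\mathcal O_w^\times$ sends $\xi$ to $x_v/a$, which is a root of $f(aT)$. So it sends some $\xi/b_i$ to $1$, and then $y_i$ is an $n$-th power at $w$. This is a contradiction.

We take $\iota_\alpha$ to be the inverse of the diagonal embedding. Condition (R2) holds because an isomorphism of models respects primes and completions.
\end{proof}

For $D\in\Dec^{d=1}(G)$, the projection $F(G)\to\Q_{p_D}$ defines a prime $\mathfrak p_D$ of $F(G)$. Let $\Omega$ be any maximal abelian extension of $F(G)$. There is a unique isomorphism $G^1\iso\Gal(\Omega/F(G))$ which sends each $\Frob(D)$ to the norm residue symbol of $p_D$ at $\mathfrak p_D$: it exists in a model, and it is unique by density. We call the resulting action of $G$ on $\Omega$ the \textbf{reciprocity action}.

\begin{defn}\label{def:Fminus}
Let $m\geq1$ and let $G$ be of $\GSC^{m+1}$-type. Let $J'\subset J$ be open normal subgroups of $G$ containing $G^{[m-1]}$. In a model their fixed fields $L\subset L'$ lie in $K_{m-1}$, so $J^2=G_L^2$ and $(J')^2=G_{L'}^2$ are of $\GSC^2$-type. The natural map $(J')^1\to J^1$ sends the decomposition group of a degree one prime of $L'$ onto that of the prime of $L$ below it. This gives a map $\Dec^{d=1}((J')^2)\to\Dec^{d=1}(J^2)$, and by pullback a ring homomorphism $R(J^2)\to R((J')^2)$. By Proposition \ref{prop:F} it restricts to a map $F(J^2)\to F((J')^2)$, which corresponds to $L\subset L'$. We put
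$$
F^-(G):=\varinjlim_JF(J^2),
$$
and let $G$ act through conjugation on the groups $J$.
\end{defn}

\begin{cor}\label{cor:Fminus}
The assignment $G\mapsto F^-(G)$ is a reconstruction of $K_{m-1}$ from groups of $\GSC^{m+1}$-type.
\end{cor}
\begin{proof}
The isomorphisms $F(J^2)\iso L$ are compatible with inclusions and satisfy (R1) and (R2). These two conditions, applied to conjugation by $g\in G$ and to the automorphism $g$ of $L_2$, show that they are $G$-equivariant.
\end{proof}

\begin{rem}
If $G$ is the Galois group of a solvably closed Galois extension of a number field, the same limit over all open normal subgroups gives Theorem \ref{thm:hoshi} without the Neukirch--Uchida theorem.
\end{rem}

\section{Reconstruction of \texorpdfstring{$K_m$ for $m\geq2$}{Km for m at least 2}}
In this section $G$ is of $\GSC^{m+1}$-type, and $\Omega$ is a field with an action of $G$ which, in some model, is equivariantly isomorphic to $K_j$ with $1\leq j\leq m$. We put $\Lambda:=\Lambda(\Omega)$. Let $\mathcal N$ be the set of open normal subgroups of $G$ which contain $G^{[j]}$, and consider the $G$-modules
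$$
\mathcal Z:=\varinjlim_{J\in\mathcal N}Z^1(J,\Lambda),\qquad
\mathcal H:=\varinjlim_{J\in\mathcal N}H^1(J,\Lambda).
$$
For $J\in\mathcal N$ we have $\Lambda^J=0$, since every $\chi_\ell(J)$ is infinite. Therefore the coboundary map $\partial$ gives an exact sequence $0\to\Lambda\to\mathcal Z\to\mathcal H\to0$, and inflation-restriction gives $\mathcal H^J=H^1(J,\Lambda)$.

\begin{defn}
A \textbf{Kummer structure} on $\Omega$ is a $G$-equivariant homomorphism $\kappa:\Omega^\times\to\mathcal H$. A \textbf{level} is a pair $(J,n)$, where $J\in\mathcal N$ acts trivially on $\mu_n(\Omega)$. At each level, $\kappa$ induces a homomorphism
$$
\kappa_{J,n}:(\Omega^J)^\times/n\to\Hom(J,\mu_n).
$$
\end{defn}

A model, together with an equivariant identification $\Omega=K_j$, gives the \textbf{standard} Kummer structure $\kappa^{\st}$. It sends $a$ to the class of the cocycle $g\mapsto(g(a^{1/n})/a^{1/n})_n$, where the $a^{1/n}\in K_{j+1}$ are compatible roots of $a$. By Kummer theory, each $\kappa^{\st}_{J,n}$ is bijective.

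\begin{lem}\label{lem:levels}
A Kummer structure $\kappa$ is determined by the maps $\kappa_{J,n}$.
\end{lem}
\begin{proof}
Suppose that $\kappa$ and $\kappa'$ agree at all levels. Let $J\in\mathcal N$, $L:=\Omega^J$ and $a\in L^\times$. Consider
$$
c:=\kappa(a)-\kappa'(a)\in H^1(J,\Lambda)\subset\varprojlim_nL^\times/n .
$$
For every $n$, the image of $c$ in $L(\mu_n)^\times/n$ is trivial. By Lemma \ref{lem:sah}, $c$ is killed by the number $t$ of roots of unity in $L$. As $L^\times$ is the product of $\mu_t$ and a free abelian group, $c$ lies in $\mu_t$. Taking $n=t$ shows that $c$ is trivial.
\end{proof}

\begin{defn}
Let $\kappa$ be a Kummer structure on $\Omega$. Put
$$
T:=\{(a,c)\in\Omega^\times\times\mathcal Z:\ c\text{ represents }\kappa(a)\}.
$$
We embed $\Lambda$ in $T$ by $\lambda\mapsto(1,\partial\lambda)$, so that $T/\Lambda=\Omega^\times$. Put $B:=(T\otimes\Q)/\Lambda$, and let $i:\Omega^\times\to B$ be the natural map. We define
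$$
\Rad(\Omega,\kappa):=\Omega[B]\big/\big([i(a)]-a:\ a\in\Omega^\times\big),
$$
where $\Omega[B]$ is the group algebra. The group $G$ acts on this ring through its actions on $\Omega$ and $B$.
\end{defn}

\begin{prop}\label{prop:rad}
In a model there is a canonical $G$-equivariant isomorphism of $K_j$-algebras $\Rad(K_j,\kappa^{\st})\iso K_{j+1}$.
\end{prop}
\begin{proof}
Let $\widetilde T$ be the group of sequences $x=(x_n)_{n\geq1}$ in $\overline K^\times$ with $x_{nd}^d=x_n$. It is uniquely divisible. Let $T'$ be the subgroup defined by $x_1\in K_j^\times$. The map
$$
T'\to T,\qquad x\mapsto(x_1,\ g\mapsto g(x)/x)
$$
is $G$-equivariant. It induces the identity on the subgroup $\Lambda$ and on the quotient $K_j^\times$, so it is an isomorphism. Hence $x\mapsto x_1$ identifies $B$ with the group of all $y\in\overline K^\times$ which have a positive power in $K_j^\times$.

Since $K_j$ contains all roots of unity, these radicals generate its maximal abelian extension $K_{j+1}$. We obtain an equivariant surjection $\Rad(K_j,\kappa^{\st})\to K_{j+1}$. A set of representatives of $B/K_j^\times$ spans the source over $K_j$. Their images are eigenvectors of $\Gal(K_{j+1}/K_j)$ with pairwise distinct characters, and so are linearly independent. Thus the surjection is injective.
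\end{proof}

\begin{Thm}\label{thm:m2}
Let $m\geq2$ and let $G$ be of $\GSC^{m+1}$-type. There is a unique Kummer structure $\kappa^-$ on $F^-(G)$ such that, for every level $(J,n)$ and every $a\in F(J^2)^\times$,
$$
\kappa^-_{J,n}(a)(\Frob(D))\equiv a^{(p_D-1)/n}\pmod{\mathfrak p_D}
$$
for all but finitely many $D\in\Dec^{d=1}(J^2)$. The assignment
$$
G\mapsto F_m(G):=\Rad(F^-(G),\kappa^-)
$$
is a reconstruction of $K_m$.
\end{Thm}
\begin{proof}
Given a model, identify $F^-(G)$ with $K_{m-1}$ by Corollary \ref{cor:Fminus}. The structure $\kappa^{\st}$ satisfies the congruences by the definition of Frobenius. Conversely, the congruences determine the character $\kappa^-_{J,n}(a)$ on a dense subset of $J^1$. By Lemma \ref{lem:levels}, $\kappa^-$ is unique and equals $\kappa^{\st}$ in every model. Proposition \ref{prop:rad} with $j=m-1$ now gives $\iota_\alpha:F_m(G)\iso K_m$. The isomorphism of that proposition commutes with isomorphisms of models, so (R2) follows from (R2) for $F^-$.
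\end{proof}

\section{Local-Global Synchronisation of Kummer Structures}
Let $m\geq1$ and let $G$ be of $\GSC^{m+1}$-type. We now study Kummer structures in the case $j=m$. Here the open subgroups $J\in\mathcal N$ need not have quotients $J^2$ of $\GSC^2$-type, so their Frobenius elements are not available. We use the following test for local triviality instead.

\begin{lem}\label{lem:cup}
Let $L_0$ be a number field and let $v$ be a finite prime of $L_0$ with $\mu_n\subset(L_0)_v$. Let $\widetilde D\subset G_{L_0}^2$ be the inverse image of $D:=D_v\subset G_{L_0}^1$. For $c\in\Hom(\widetilde D,\mu_n)$ the following are equivalent.

(i) The character $c$ vanishes on the decomposition groups of all primes of $(L_0)_2$ above $v$.

(ii) We have $\theta\cup c=0$ in $H^2(\widetilde D,\mu_n)$ for every $\theta\in\Hom(D,\Z/n)$.
\end{lem}
\begin{proof}
Let $E$ be the fixed field of $D$, so that $G_E$ surjects onto $\widetilde D$. We first show that $\theta\cup c$ vanishes as soon as its inflation to $G_E$ does. Suppose that, in additive notation,
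$$
\theta(g)c(h)=f(g)+f(h)-f(gh)\qquad(g,h\in G_E).
$$
If $g$ fixes $(L_0)_1$, then $\theta(g)=0$ and $f(gh)=f(g)+f(h)$. So $f$ is a homomorphism on $G_{(L_0)_1}$. It therefore vanishes on $G_{(L_0)_2}$, and is constant on the cosets of this group. Thus $f$ factors through $\widetilde D$, as required.

By \eqref{eq:GW} and Lemma \ref{lem:brauer} (i), applied to the prime powers dividing $n$, condition (ii) now says that each $\theta\cup c$ vanishes on every decomposition group of $G_E$ above $v$. Such a group is a copy of $G_{(L_0)_v}$. By \eqref{eq:GW}, all its characters with values in $\Z/n$ are restrictions of characters $\theta$. Local Tate duality gives the equivalence with (i).
\end{proof}

For the rest of this section, let $\Omega:=F_m(G)$ if $m\geq2$. If $m=1$, let $\Omega$ be any maximal abelian extension of $F(G)$ with the reciprocity action. In a model, we identify $\Omega$ equivariantly with $K_m$, extending the identification $F^-(G)=K_{m-1}$. Put
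$$
C:=G^{[m,m-1]},\qquad \mathcal U:=\big(\Zh[[C]]^\times\big)^G,
$$
where $G$ acts on the abelian group $C$ by conjugation. The ring $\Zh[[C]]$ acts on $\mathcal H$, and so $\mathcal U$ acts on the set of Kummer structures on $\Omega$.

For a level $(J,n)$ we write
$$
J_0:=JG^{[m-1]},\qquad L:=\Omega^J,\qquad L_0:=\Omega^{J_0}=F(J_0^2),\qquad\Delta:=J_0/J .
$$
The group $\Delta=\Gal(L/L_0)$ is a quotient of $C$, and $\Zh[[C]]$ is the inverse limit of the rings $(\Z/n)[\Delta]$ over all levels. Since $J\supset J_0^{[1]}$, every character of $J$ factors through the image of $J$ in $J_0^2$. Let $D\in\Dec^{d=1}(J_0^2)$ be such that $\mathfrak p_D$ splits completely in $L$. Then this image contains the inverse image $\widetilde D\subset J_0^2$ of $D$, so characters of $J$ can be restricted to $\widetilde D$.

\begin{defn}\label{def:adm}
A Kummer structure $\kappa$ on $\Omega$ is \textbf{admissible} if the following hold at every level $(J,n)$.

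(1) The map $\kappa_{J,n}$ is surjective.

(2) Let $D\in\Dec^{d=1}(J_0^2)$ be such that $\mathfrak p_D$ splits completely in $L$. Let $a\in L^\times$ be an $n$-th power in all completions of $L$ above $\mathfrak p_D$. Then $\theta\cup\kappa_{J,n}(a)=0$ in $H^2(\widetilde D,\mu_n)$ for all $\theta\in\Hom(D,\Z/n)$.
\end{defn}

The next lemma relies on free modules over a group ring, as does Uchida's part of the Neukirch--Uchida theorem.

\begin{lem}\label{lem:scalar}
Let $L/L_0$ be a finite abelian extension of number fields with group $\Delta$ and with $\mu_n\subset L$. Put $R:=(\Z/n)[\Delta]$ and $X:=L^\times/n$, written additively. For a prime $v$ of $L_0$, let $X_v\subset X$ consist of the classes which are locally trivial at all primes above $v$. Let $\varphi$ be an endomorphism of the abelian group $X$ such that $\varphi(X_v)\subset X_v$ for every degree one prime $v$ which splits completely in $L$. Then $\varphi$ is multiplication by a unique $u\in R$. If $\varphi$ is surjective, then $u$ is a unit.
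\end{lem}
\begin{proof}
We claim that $\varphi(x)\in Rx$ for every $x\in X$. If not, Kummer theory gives an element of $G_L$ which pairs trivially with the finite group $Rx$ and non-trivially with $\varphi(x)$. By the Chebotarev theorem there is a degree one prime $w$ of $L$ at which all conjugates of $x$ are locally trivial and $\varphi(x)$ is not. The prime $v$ below $w$ has degree one and splits completely in $L$. We have $x\in X_v$ and $\varphi(x)\notin X_v$, a contradiction.

If $v$ is a finite prime which splits completely in $L$, the valuations above $v$ give a surjective $R$-linear map
$$
\dv_v:X\to\bigoplus_{w\mid v}\Z/n\cong R .
$$
This shows that $u$ is unique if it exists, and that it is a unit if $\varphi$ is surjective.

Let $\Sigma\subset X$ be finite. Choose such a prime $v$ with $\dv_v(\Sigma)=0$, and choose $y$ with $\dv_v(y)=1$. Write $\varphi(y)=uy$. For $x\in\Sigma$, write $\varphi(x+y)=u'(x+y)$. The map $\dv_v$ kills $\varphi(x)\in Rx$, so applying it gives $u'=u$. Hence $\varphi(x)=ux$ for all $x\in\Sigma$. Since $R$ is finite, one $u$ works for all $\Sigma$.
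\end{proof}

\begin{Thm}[Local-Global Synchronisation]\label{thm:sync}
In every model, $\kappa^{\st}$ is admissible. The group $\mathcal U$ acts simply transitively on the set of admissible Kummer structures on $\Omega$.
\end{Thm}
\begin{proof}
For a Kummer structure $\kappa$ and a level $(J,n)$, put $\varphi_{J,n}:=(\kappa^{\st}_{J,n})^{-1}\circ\kappa_{J,n}$. This is a $G$-equivariant endomorphism of $L^\times/n$. By Lemma \ref{lem:cup}, $\kappa$ is admissible if and only if every $\varphi_{J,n}$ is surjective and satisfies the hypothesis of Lemma \ref{lem:scalar}. If $\kappa=u\kappa^{\st}$ with $u\in\mathcal U$, then $\varphi_{J,n}$ is multiplication by $u$. So $u\kappa^{\st}$ is admissible, and it determines $u$.

Conversely, let $\kappa$ be admissible. By Lemma \ref{lem:scalar}, $\varphi_{J,n}$ is multiplication by a unique unit $u_{J,n}\in(\Z/n)[\Delta]$. By uniqueness, $u_{J,n}$ is $G$-invariant. Let $(J',n')$ be a level with $J'\subset J$ and $n\mid n'$. Put $L':=\Omega^{J'}$, and let $\bar u$ be the image of $u_{J',n'}$ in $(\Z/n)[\Delta]$. For $y\in L^\times/n$, the classes $\bar uy$ and $u_{J,n}y$ have the same image in $L'^\times/n$. Choose a prime $v$ of $L_0$ which splits completely in $L'$, and choose $y$ with $\dv_v(y)=1$. Comparing valuations above $v$ gives $\bar u=u_{J,n}$.

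The units $u_{J,n}$ therefore define an element $u\in\mathcal U$. The structures $\kappa$ and $u\kappa^{\st}$ agree at every level, so they are equal by Lemma \ref{lem:levels}.
\end{proof}

\section{Reconstruction of the Maximal Abelian Extension}
Let $G$ be of $\GSC^2$-type and put $\Gamma:=G^1$, so that $\mathcal U=\Zh[[\Gamma]]^\times$. The $F(G)$-isomorphisms between two maximal abelian extensions of $F(G)$ form a $\Gamma$-torsor, and all of them respect the reciprocity actions. To obtain a functor we must single out one of them.

\begin{defn}
Let $s:\Zh[[\Gamma]]\to\Gamma$ be the continuous $\Zh$-linear extension of the identity of $\Gamma$. The \textbf{barycentre} of $u\in\mathcal U$ is
$$
b(u):=s(u)^{1/\aug(u)}\in\Gamma .
$$
A \textbf{marking} is a pair $(\Omega,\kappa)$, where $\Omega$ is a maximal abelian extension of $F(G)$ and $\kappa$ is an admissible Kummer structure on $\Omega$.
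\end{defn}

We have $s(uu')=s(u)^{\aug(u')}s(u')^{\aug(u)}$, since both sides are continuous and bilinear and agree on $\Gamma\times\Gamma$. Hence $b:\mathcal U\to\Gamma$ is a homomorphism. It is the identity on $\Gamma$ and is trivial on $\Zh^\times$.

Let $(\Omega,\kappa)$ and $(\Omega',\kappa')$ be markings, and let $\tau:\Omega\iso\Omega'$ be an $F(G)$-isomorphism. Transporting $\kappa$ along $\tau$, on both $\Omega^\times$ and $\Lambda(\Omega)$, gives an admissible structure $\tau_*\kappa$ on $\Omega'$. By Theorem \ref{thm:sync}, $\tau_*\kappa=u\kappa'$ for a unique $u\in\mathcal U$. We put $\delta(\tau):=b(u)$.

\begin{lem}\label{lem:bary}
Between any two markings there is exactly one $F(G)$-isomorphism $\tau$ with $\delta(\tau)=1$. These isomorphisms are closed under composition.
\end{lem}
\begin{proof}
Transport commutes with the action of $\mathcal U$, so $\delta(\tau'\tau)=\delta(\tau')\delta(\tau)$. Regard $\gamma\in\Gamma$ as a map from the marking $(\Omega,\kappa)$ to itself. It acts on $\Lambda(\Omega)$ by $\chi(\gamma)$, so
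$$
(\gamma_*\kappa)(a)=\chi(\gamma)\,\kappa(\gamma^{-1}a)=\big(\chi(\gamma)\gamma^{-1}\big)\cdot\kappa(a).
$$
Thus $\delta(\gamma)=\gamma^{-1}$. For any $\tau$, exactly one of the isomorphisms $\tau\gamma$ therefore has trivial $\delta$.
\end{proof}

\begin{defn}
We define $F_1(G)$ to be the field of families
$$
(a_{(\Omega,\kappa)})\in\prod_{(\Omega,\kappa)}\Omega
$$
which are compatible with the isomorphisms of Lemma \ref{lem:bary}. To make the index a set, we use the markings whose underlying field is a subfield of $\mathbb C$. The group $G$ acts on $F_1(G)$ through the reciprocity actions.
\end{defn}

\begin{Thm}[Theorem \ref{main1} (i)]\label{thm:all}
For every $m\geq1$, the assignment $G\mapsto F_m(G)$ is a reconstruction of $K_m$ from groups of $\GSC^{m+1}$-type.
\end{Thm}
\begin{proof}
For $m\geq2$ this is Theorem \ref{thm:m2}. Let $m=1$ and let $\alpha$ be a model. Regard $K_1$ as an extension of $F(G)$ by Proposition \ref{prop:F}. The reciprocity action on $K_1$ is then the action through $\alpha$, and $(K_1,\kappa^{\st})$ is a marking. Lemma \ref{lem:bary} gives an equivariant isomorphism $\iota_\alpha:F_1(G)\iso K_1$.

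Let $\tau$ be an isomorphism from $\alpha$ to another model $\alpha'$. By (R2) for $F$, the restriction $\tau|_{K_1}$ is an $F(G)$-isomorphism. It carries the standard Kummer structure of $\alpha$ to that of $\alpha'$, because $\tau$ is equivariant on all radicals in $K_2$. Hence $\delta(\tau|_{K_1})=1$, which is (R2).
\end{proof}

\section{Reconstruction inside the Last Layer}
Let $m\geq1$ and let $G$ be of $\GSC^{m+1}$-type. We keep the notation $C$ and $\mathcal U$ of Section 5. We put $A:=G^{[m]}$, and write this $\Zh[[C]]$-module additively. Let $e_\ell\in\Z_\ell[[C]]$ be the idempotent given by averaging over $C^{(\ell')}$, and put
$$
e:=(e_\ell)_\ell\in\Zh[[C]],\qquad A':=(1-e)A .
$$
The subgroup $A'$ is normal in $G$. Part (ii) of the next lemma is a profinite form of the classical splitting of a group over an abelian nilpotent residual.

\begin{lem}\label{lem:split}
(i) The group $G^{[m-1]}/A'$ is the maximal pronilpotent quotient of $G^{[m-1]}$. So in a model, the fixed field of $A'$ is $K_m^{\nil}$.

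(ii) There is a subgroup $G'$ with $G=A'\rtimes G'$.

(iii) We have $A'\neq A$, and no element of $G$ acts on $A'$ as $-1$. In particular $2A'\neq0$.
\end{lem}
\begin{proof}
(i) In a pronilpotent group, elements of coprime orders commute. So $A'$ dies in every pronilpotent quotient of $G^{[m-1]}$. Conversely, $P:=G^{[m-1]}/A'$ is an extension of the abelian group $C$ by $A/A'$, and it acts on each $(A/A')^{(\ell)}$ through a pro-$\ell$ group. Hence all chief factors of its finite quotients are central, and $P$ is pronilpotent.

(ii) The group $P^{(\ell')}$ is normal in $G/A'$ and maps onto $C^{(\ell')}$. Let $M$ be a finite quotient of the $G$-module $(A')^{(\ell)}$. Then $P^{(\ell')}$ has no non-zero invariants in $M$, and has no higher cohomology with values in $M$. By the Hochschild--Serre spectral sequence, $H^i(G/A',M)=0$ for all $i$. The module $A'$ is a countable inverse limit of finite products of such modules, with surjective transition maps. Hence $H^2(G/A',A')=0$, and the extension splits.

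(iii) By Shafarevich's theorem, every finite solvable group is a Galois group over $K$ (Theorem 9.6.1 in \cite{NSW}). So every finite group of derived length at most $m+1$ is a quotient of $G$. A $2$-group of derived length $m+1$ shows that $A'\neq A$.

Next let $Q$ be a finite $2$-group of derived length $m$, and put $Q_*:=Q^{[m-1]}\neq1$. The module $M:=[\F_3[Q],Q_*]$ is non-zero and has trivial $Q_*$-coinvariants. Consider the $(Q\times Q)$-module
$$
M':=(M\otimes\F_3)\oplus(\F_3\otimes M)\oplus(M\otimes M)
$$
and the group $W:=M'\rtimes(Q\times Q)$, which is a quotient of $G$. Since $[M',Q_*\times Q_*]=M'$, we have $W^{[m-1]}=M'\rtimes(Q_*\times Q_*)$, and the maximal nilpotent quotient of this group is $Q_*\times Q_*$. By (i), $A'$ maps onto $M'$. An element which acts as $-1$ on the first two summands of $M'$ acts as $+1$ on the third. So no element of $G$ acts as $-1$ on $A'$.
\end{proof}

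Fix $G'$ as in (ii). For $u\in\mathcal U$, multiplication by $u$ on $A'$ commutes with $G$. So there is an automorphism $\phi_u$ of $G$ which acts as $u$ on $A'$ and as the identity on $G'$. It induces the identity on $G/A'$.

\begin{prop}[Theorem \ref{main1} (ii)]
For every $n\geq1$ and every number field $K$, some automorphism of $G_K^n$ is not induced by an automorphism of $K_n$. Hence $K_n$ has no reconstruction from groups of $\GSC^n$-type.
\end{prop}
\begin{proof}
For $n=1$, take inversion. It changes $\chi$ to $\chi^{-1}$, whereas automorphisms induced by $\Aut(K_1)$ preserve $\chi$.

Let $n=m+1\geq2$ and $G=G_K^n$, and suppose that $\tau\in\Aut(K_n)$ induces $\phi_{-1}$. Then $\tau$ preserves $K$ and $K_2$. The automorphism $\phi_{-1}$ is trivial on $G^1$, so it acts trivially on $\Dec(G^2)$, on $R(G^2)$ and on $F(G^2)$. By (R1) and (R2) for $F$, the map $\tau$ is the identity on $K$. So $\tau$ is an element of $G$ acting on $A'$ as $-1$, contrary to Lemma \ref{lem:split} (iii).

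Finally, given a reconstruction of $K_n$, every automorphism $\phi$ would be induced by $\iota_{\alpha\phi}\circ\iota_\alpha^{-1}$.
\end{proof}

From now on we assume that $m\geq2$. We begin by computing $\mathcal U$.

\begin{lem}\label{lem:tate}
Let $j\geq1$. Every open subgroup of $G_K^j$ contains a subgroup $Z\cong\Z_\ell$. No such $Z$ fixes a non-trivial element of the pro-$\ell$ part of $G_K^{[j+1,j]}$. In particular $A^G=0$ and $C^G=1$.
\end{lem}
\begin{proof}
The character $\chi_\ell$ has infinite image on an $\ell$-Sylow subgroup of an open subgroup. This gives the first assertion. The group of $Z$-fixed points is dual to $H^1(Z,H^1(K_j,\Q_\ell/\Z_\ell))$. As $Z$ has cohomological dimension $1$, the latter embeds in $H^2(K_j^Z,\Q_\ell/\Z_\ell)$. This group is zero by passage to the limit in Tate's theorem that $H^2(L,\Q/\Z)=0$ for every number field $L$ (Theorem 4 in \cite{Se}).
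\end{proof}

Let $X_\ell$ be the set of characters $\psi:C^{(\ell')}\to\overline\Q_\ell^\times$ of finite order. We divide $X_\ell$ into \emph{classes}, namely the orbits under the action of $G$ and the map $\psi\mapsto\psi^\ell$. Each class is finite, and the trivial character forms a class by itself.

\begin{defn}\label{def:sharp}
A non-trivial character $\psi\in X_2$, and also its class, is \textbf{exceptional} if $\psi^2$ is $G$-conjugate to $\psi$. In a model, $\ker\psi$ is a subgroup of the prime-to-$2$ part of $\Gal(K_m/K_{m-1})$. We define $K_m^\sharp$ to be the field generated over $K_m^{\nil}$ by the square roots of all elements of the fields $K_m^{\ker\psi}$, with $\psi$ exceptional.

On the side of groups, we put $\mathcal U_1:=\{u\in\mathcal U:\aug(u)=1\}$. We let $N\subset A$ be the subgroup topologically generated by the groups $(u-1)A$ with $u\in\mathcal U_1$. It is normal in $G$.
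\end{defn}

\begin{lem}\label{lem:units}
Every $u\in\mathcal U_1$ satisfies $ue=e$. We have $2A'\subset N\subset A'$, and in every model the fixed field of $N$ is $K_m^\sharp$.
\end{lem}
\begin{proof}
We first show that every $u\in\Z_\ell[[C]]^G$ lies in $\Z_\ell[[C^{(\ell')}]]$. For $\psi\in X_\ell$, applying $\psi$ to the prime-to-$\ell$ factor of $C$ gives a $\Z_\ell[\psi]$-valued measure $u_\psi$ on $C^{(\ell)}$. It suffices to show that each $u_\psi$ is supported at $1$.

Let $Y\subset C^{(\ell)}\setminus\{1\}$ be compact and open. The stabiliser of $\psi$ and $Y$ in $G^{m-1}$ is open, so it contains a subgroup $Z\cong\Z_\ell$. Let $z$ be a generator of $Z$, and let $k\geq0$. By Lemma \ref{lem:tate}, the compact set $\{z^{\ell^k}(y)y^{-1}:y\in Y\}$ does not contain $1$. So it is disjoint from some $G$-stable open subgroup $C_0\subset C^{(\ell)}$. We may take $C_0$ so small that $Y$ is a union of cosets of $C_0$. Every $Z$-orbit of these cosets then has length divisible by $\ell^{k+1}$. As $u_\psi$ is $Z$-invariant, $u_\psi(Y)$ is divisible by $\ell^{k+1}$. Since $k$ is arbitrary, $u_\psi(Y)=0$.

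The ring $\Z_\ell[[C^{(\ell')}]]$ is the product of the unramified rings $\Z_\ell[\psi]$, where $\psi$ runs over $X_\ell$ modulo $\psi\mapsto\psi^\ell$. Taking invariants, we get
$$
\Z_\ell[[C]]^G=\prod_oW_o ,
$$
where $o$ runs over the classes in $X_\ell$. Here, for $\psi\in o$, $W_o$ is the subring of $\Z_\ell[\psi]$ fixed by the $i$-th power of Frobenius for all $i$ such that $\psi^{\ell^i}$ is $G$-conjugate to $\psi$. The factor of the trivial class has idempotent $e_\ell$, and the projection onto it is $\aug$. So $ue=e$ for $u\in\mathcal U_1$, and $\mathcal U_1$ is the product of the groups $W_o^\times$ over all $\ell$ and all non-trivial $o$.

For non-trivial $o$, the residue field of $W_o$ is $\F_2$ exactly when $o$ is exceptional. Hence the elements $u-1$ with $u\in W_o^\times$ generate the ideal $2W_o$ if $o$ is exceptional, and the unit ideal otherwise. Let $A'=\prod A_o$ be the decomposition given by the idempotents of the non-trivial classes, for all $\ell$. We conclude that
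$$
N=\prod_{o\text{ exceptional}}2A_o\times\prod_{o\text{ not exceptional}}A_o .
$$

Finally let $\psi$ be exceptional. Since $\ker\psi$ has odd order, $(K_m^{\ker\psi})^\times/2=(K_m^\times/2)^{\ker\psi}$. So adjoining to $K_m$ the square roots of all elements of $K_m^{\ker\psi}$ gives the extension whose group is the module of coinvariants $(A/2A)_{\ker\psi}$. This module is the product of the components of $A/2A$ which belong to the powers of $\psi$. Each power of $\psi$ is exceptional or trivial. Hence the intersection of $A'$ with the kernels of all the maps $A\to(A/2A)_{\ker\psi}$ is $N$. By Lemma \ref{lem:split} (i), this intersection is $\Gal(K_{m+1}/K_m^\sharp)$.
\end{proof}

With Lemma \ref{lem:split} (iii), this gives the strict inclusions $K_m\subsetneq K_m^{\nil}$ and $K_m^\sharp\subsetneq K_{m+1}$ stated in the introduction. Let $u\mapsto u^\vee$ be the involution of $\Zh[[C]]$ induced by inversion on $C$. It preserves $\mathcal U_1$ and fixes $e$.

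\begin{lem}\label{lem:twist}
Let $u\in\mathcal U_1$. Then $\phi_u$ acts on $A$ as $u$, preserves $N$, and induces the identity on $G/N$. On the module $\mathcal H$ attached to $F_m(G)$, the pullback $\phi_u^*$ is multiplication by $u^\vee$.
\end{lem}
\begin{proof}
The submodule $A\cap G'$ is a complement of $A'$ in $A$, so it equals $eA$. As $ue=e$, the map $\phi_u$ acts on all of $A$ as $u$, and so preserves $N$. It is trivial modulo $N$ because $(u-1)A'\subset N$.

Let $J\supset A$ be open and normal in $G$. Since $\phi_u$ is trivial on $G/A$, the map $\phi_u^*$ acts on $H^1(J,\Lambda)$ and commutes with $G$. As $m\geq2$, the group $C$ acts trivially on $\Lambda$. Hence
\begin{equation}\label{eq:res}
(xc)|_A=c|_A\circ x^\vee\qquad\text{for }x\in\Zh[[C]],\ c\in H^1(J,\Lambda).
\end{equation}
Suppose that $c=ec$. By \eqref{eq:res}, a cocycle representing $c$ vanishes on $A'$, and so factors through $J/A'$. Thus $\phi_u^*c=c=u^\vee c$.

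Suppose instead that $ec=0$, and put $c':=\phi_u^*c-u^\vee c$. Then $ec'=0$, and $c'|_A=0$ by \eqref{eq:res}. So the $\ell$-part of $c'$ is represented by a cocycle on $\bar J:=J/A$. This cocycle vanishes on the prime-to-$\ell$ group $\bar J\cap C^{(\ell')}$, so it factors through $\bar J/(\bar J\cap C^{(\ell')})$. Conjugation by $C^{(\ell')}$ is trivial on this quotient. As this holds for every $\ell$, we get $c'=ec'=0$.
\end{proof}

\begin{defn}
An admissible Kummer structure $\kappa$ on $F_m(G)$ is \textbf{normalised} if $\kappa(2)=\kappa^-(2)$ in $H^1(G,\Lambda)$, where $\kappa^-$ is as in Theorem \ref{thm:m2}. For such $\kappa$ we put
$$
E_\kappa:=\Rad(F_m(G),\kappa)^N .
$$
\end{defn}

\begin{Thm}[Theorem \ref{main2}]
Let $m\geq2$ and let $G$ be of $\GSC^{m+1}$-type.

(i) For any two normalised structures $\kappa,\kappa'$, there is a unique $G$-equivariant $F_m(G)$-isomorphism $E_\kappa\iso E_{\kappa'}$. Let $F_m^\sharp(G)\subset\prod_\kappa E_\kappa$ be the field of families compatible with these isomorphisms. Then $G\mapsto F_m^\sharp(G)$ is a reconstruction of $K_m^\sharp$.

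(ii) Every field $E$ as in Theorem \ref{main2} (ii) is contained in $K_m^\sharp$.
\end{Thm}
\begin{proof}
(i) Fix a model $\alpha$, and identify $F_m(G)$ with $K_m$ by $\iota_\alpha$. For $u\in\mathcal U$ we have $(u\kappa^{\st})(2)=\aug(u)\kappa^-(2)$. The class of $2$ in $\varprojlim_nK^\times/n$ has trivial annihilator in $\Zh$, as one sees from a valuation above $2$. By Theorem \ref{thm:sync} and Lemma \ref{lem:twist}, the normalised structures are therefore exactly the
$$
\kappa=u^\vee\kappa^{\st}=\phi_u^*\circ\kappa^{\st},\qquad u\in\mathcal U_1 .
$$
Such a $\kappa$ is the standard Kummer structure of the model $\alpha\phi_u$, for the same identification $F_m(G)=K_m$. By Proposition \ref{prop:rad}, $\Rad(F_m(G),\kappa)$ is $K_m$-isomorphic to $K_{m+1}$, with $g\in G$ acting as $\phi_u(g)$. Now $\phi_u$ preserves $N$ and is trivial on $G/N$. Taking $N$-invariants and using Lemma \ref{lem:units}, we obtain an $\alpha$-equivariant $K_m$-isomorphism $E_\kappa\iso K_m^\sharp$.

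This isomorphism is unique. Indeed, an equivariant $K_m$-automorphism of $K_m^\sharp$ is an element of $(A/N)^G$. Such an element is fixed by $e$. Since $eN=0$, we have $e(A/N)\cong eA$, and $A^G=0$ by Lemma \ref{lem:tate}.

The first assertion follows. Moreover, $\iota_\alpha$ extends uniquely to an $\alpha$-equivariant isomorphism $F_m^\sharp(G)\iso K_m^\sharp$. By this uniqueness, (R2) for $F_m^\sharp$ follows from (R2) for $F_m$.

(ii) Identify $G$ with $G_K^{m+1}$ by some $\alpha$, and let $u\in\mathcal U_1$. The hypothesis, applied to $\alpha$ and $\alpha\phi_u$, gives $\tau\in\Aut(E)$ with $\tau g\tau^{-1}=\phi_u(g)$ on $E$ for all $g\in G$. Since $\phi_u(A)=A$, the map $\tau$ preserves $K_m=E^A$. Its restriction to $K_m$ commutes with $G^m$, so it is an automorphism of the model of $G^m$. By (R2) in Theorem \ref{thm:all}, applied with $m-1$ in place of $m$, it is the identity on $K_{m-1}$. Hence $\tau|_{K_m}\in C^G$, and this group is trivial by Lemma \ref{lem:tate}.

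So $\tau$ lies in the abelian group $\Gal(E/K_m)$, and commutes with the action of $A$ on $E$. Therefore $\phi_u(a)=ua$ and $a$ act in the same way on $E$ for every $a\in A$. As $u$ was arbitrary, $N$ fixes $E$. By Lemma \ref{lem:units}, $E\subset K_m^\sharp$.
\end{proof}

\begin{rem}
The count of steps in Theorem \ref{main1} is as follows. The local theory uses two steps, and the passage from local data to the field uses none. This gives $K_{m-1}$ from $G_K^{m+1}$. One step is then regained, by radicals if $m\geq2$ and by barycentres if $m=1$. For $m=1$ we have shown that $K_1$ can be reconstructed from $G_K^2$ and that $K_2$ cannot. We do not determine which of the fields strictly between them can.
\end{rem}

\end{document}
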